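\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{note}{Note}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newtheorem{question}{Question}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hbar}{\overline{\mathcal{H}}}

\title{Haagerup--Izumi categories of Lie type \\ and new simple modular tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

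\begin{document}
\maketitle

\begin{abstract}\footnotesize
\noindent Let $\cH$ be the Fibonacci category, the Haagerup category, or any Haagerup--Izumi category of odd order in standard form. For each Dynkin diagram $\Gamma$ of Type A, D or E we construct a unitary fusion category $\cH(\Gamma)$ which is built from copies of $\cH$ as a Chevalley group is built from copies of $SL_2$. In particular, the Iwahori--Hecke algebra of every simply laced Weyl group, with quadratic relation $X^2=1+X$, is the Grothendieck ring of a unitary fusion category. We classify the fusion subcategories of $\cH(\Gamma)$ and deduce that in rank at least 2 its center becomes simple after passing to local modules of Type D. This gives a new family of simple unitary modular tensor categories of unbounded Lie rank.
\end{abstract}

\section{Introduction}

Every modular tensor category is a Deligne product of prime ones \cite{Mu}. The most basic primes are the \emph{simple} categories, which have no nontrivial proper fusion subcategories. Schopieray \cite{Sch} found a large supply of them: apart from explicit exceptions, condensing all simple currents in a quantum group category $\cC(\mathfrak g,k)$, when this is possible, leaves a simple category $\cC(\mathfrak g,k)_R^0$. His stated motivation is a list of building blocks comparable to the list of finite simple groups. Here we add to this list a family which resembles the Chevalley groups and requires no quantum group of higher rank. Theorem \ref{th:exist} attaches a unitary fusion category $\cH(\Gamma)$ to a Haagerup--Izumi category $\cH$ and a simply laced Dynkin diagram $\Gamma$. Theorem \ref{th:simple} extracts a simple modular tensor category $\cS(\cH,\Gamma)$ from its center.

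The resemblance can be stated in numbers. Let $\delta$ be the dimension of a noninvertible simple object of $\cH$ and let $q=\delta^2$, a real quadratic unit. If the Weyl group of $\Gamma$ has degrees $d_1,\ldots,d_r$, then
\begin{equation}\label{eq:order}
\dim\cH(\Gamma)=q^{-r/2}\prod_{i=1}^r(q^{d_i}-1).
\end{equation}
Up to a unit, this is the formula for the order of the simply connected Chevalley group over a field with $q$ elements. The fusion subcategories of $\cH(\Gamma)$ are described by standard parabolic subgroups (Theorem \ref{th:sub}). The degrees of the unipotent principal series characters, evaluated at $q$, are dimensions of simple objects of $\cS(\cH,\Gamma)$. The Fibonacci category alone already produces infinitely many of these simple categories.

The known exotic unitary fusion categories are, up to standard constructions, almost all \emph{quadratic}: the invertible objects act transitively on the remaining simple objects. The Haagerup category \cite{AH} was the first. Izumi \cite{Iz} and Evans and Gannon \cite{EG} began a series of generalizations, and infinite families of quadratic categories were announced in 2026 \cite{RW,odd}. The extended Haagerup categories \cite{BMPS} are the best known exception. In our construction the Haagerup--Izumi series is the case of rank one. The closest earlier result in higher rank is Liu's classification of compositions of two $A_4$ subfactors \cite{Liu}, together with the related constructions in \cite{IMP}. It contains the Fibonacci category of Type $A_2$. We know of no earlier occurrence of any other $\cH(\Gamma)$ with $\Gamma$ connected of rank at least 2. Theorem \ref{th:new} shows that in rank at least 4 our categories are not Morita equivalent to quadratic ones, and that almost none of the $\cS(\cH,\Gamma)$ occur in Schopieray's list.

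The proof lifts to categories the classical construction of a Hecke algebra from commuting left and right actions \cite[Chapter 7]{Hum}. Everything reduces to one flatness condition in Type $A_2$, in the spirit of Ocneanu's connections, and that condition is a tetrahedral symmetry of the $6j$-symbols of $\cH$. Several ideas suggested the construction, although none is used in the proof. These are the description of configurations of flags by three-term Ptolemy relations \cite{FG,GTZ}, the calculus of weaves \cite{CGGS}, and the appearance of Haagerup--Izumi modular data in gauge theories with group $SU(2)$ \cite{GK}.

Section \ref{sec:pre} collects definitions and prior results. The categories are constructed in Section \ref{sec:main}, and their subcategories and centers are studied in Section \ref{sec:simple}. Section \ref{sec:quest} records what remains open. In particular our categories are Witt trivial, so they do not decide whether the classes $[\cC(\mathfrak g,k)]$ generate the unitary Witt group.

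\section{Preliminaries}\label{sec:pre}

\subsection{Fusion categories and their centers}

We work over $\mathbb C$ and refer to \cite{EGNO} for fusion categories and their module and bimodule categories. All dimensions are Frobenius--Perron dimensions, which agree with categorical dimensions in the unitary case. The center $\cZ(\cA)$ of a unitary fusion category $\cA$ is a unitary modular tensor category of dimension $\dim(\cA)^2$. The following facts are needed only in Section \ref{sec:simple}.

\begin{itemize}
\item[(F1)] If $\cD\to\cA$ is a surjective tensor functor of fusion categories, then $\dim\cD\geq\dim\cA$, with equality only for an equivalence \cite[Section 6.3]{EGNO}.
\item[(F2)] If $\cD$ is a fusion subcategory of a modular tensor category $\cC$, with relative commutant $\cD'$, then $\dim\cD\cdot\dim\cD'=\dim\cC$ \cite[Theorem 3.2]{Mu}.
\item[(F3)] Let $R$ be the regular algebra of a Tannakian subcategory of $\cZ(\cA)$ which embeds into $\cA$. Then the center of the de-equivariantization $\cA_R$ is the category of local modules $\cZ(\cA)_R^0$ \cite[Proposition 2.10]{ENO}. As in \cite{Sch}, we say $R$ is of \emph{Type D} when the Tannakian subcategory is pointed.
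\item[(F4)] On the complexified Grothendieck ring of a spherical fusion category $\cA$, write the coefficient of $\one$ as $\sum_E\chi_E/f_E$, a sum over irreducible characters. For each $E$ there is a simple object of $\cZ(\cA)$ of dimension $\dim(\cA)/f_E$ \cite[Theorem 2.13]{Os}.
\end{itemize}

\subsection{Haagerup--Izumi categories}

Let $G$ be an additive abelian group of odd order $n$, and let $\delta>0$ satisfy $\delta^2=1+n\delta$. Let $D=G\rtimes\langle\rho\rangle$ be the generalized dihedral group, and put $\rho_g=g\rho$. A \emph{Haagerup--Izumi category} has its simple objects indexed by $D$, with
\[
a\otimes b=ab\quad\text{if }a\in G\text{ or }b\in G,\qquad\qquad a\otimes b=ab\oplus\bigoplus_{g\in G}\rho_g\quad\text{otherwise.}
\]
Choose a unit vector in each nonzero space $\mathrm{Hom}(c,a\otimes b)$. Then $\mathrm{Hom}(d,a\otimes b\otimes c)$ has one basis indexed by summands $m\subset a\otimes b$ and another indexed by summands $m'\subset b\otimes c$. We write $F^{abc}_d(m,m')$ for the coefficient of the vector $m$ in the expansion of the vector $m'$.

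\begin{definition}\label{def:standard}
A unitary Haagerup--Izumi category $\cH$ is in \emph{standard form} if there is a function $A:G\times G\to\mathbb C$ with
\begin{equation}\label{eq:sym}
\overline{A(h,k)}=A(h-k,-k)
\end{equation}
such that the symbols of $\cH$ are as follows.
\begin{itemize}
\item[(i)] If one of the four outer labels lies in $G$, then the matrix $F$ is the $1\times1$ matrix $1$ whenever it is nonempty.
\item[(ii)] If the outer labels are $\rho_a,\rho_b,\rho_c,\rho_d$, then
\[
F(\rho_g,\rho_h)=A(g+h-a-c,\;b+d-a-c).
\]
When $a+c=b+d$, each basis has one further vector, with invertible label, which we denote by $*$. In that case $F(*,*)=\delta^{-1}$ and $F(*,\rho_g)=F(\rho_g,*)=\delta^{-1/2}$.
\end{itemize}
\end{definition}

The matrices in (ii) always have size at least 2. The formulas also show that the symbols are \emph{gauge invariant}: for $t_0,\ldots,t_3\in G$, neither the admissibility of the labels nor the value of $F^{abc}_d(m,m')$ changes under
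\begin{equation}\label{eq:gauge}
(a,b,c,d,m,m')\mapsto(t_0at_1^{-1},\,t_1bt_2^{-1},\,t_2ct_3^{-1},\,t_0dt_3^{-1},\,t_0mt_2^{-1},\,t_1m't_3^{-1}).
\end{equation}

\begin{example}
For $G=0$ we have $\delta=\phi:=(1+\sqrt5)/2$, and $A(0,0)=-1/\phi$ gives the usual symbols of the Fibonacci category.
\end{example}

\begin{example}
Izumi \cite[Section 7]{Iz} constructs Haagerup--Izumi categories from endomorphisms of a Cuntz algebra with generators $V$ and $V_g$, $g\in G$. His data are a matrix $A$ and a cube root of unity. When the latter is $1$, the group $G$ acts by $g(V)=V$ and $g(V_h)=V_{h+2g}$, and
\begin{align*}
\rho(V)&=\delta^{-1}V+\delta^{-1/2}\textstyle\sum_gV_gV_g,\\
\rho(V_g)&=\delta^{-1/2}VV_{-g}^*+V_{-g}VV^*+\textstyle\sum_{h,k}A(h+g,k+g)V_hV_{g+h+k}V_k^*.
\end{align*}
His matrices satisfy $A(h,k)=\overline{A(k,h)}=A(-k,h-k)$, which implies (\ref{eq:sym}). Take $V$ and $V_{c+a-b}$ as the unit vectors for the invertible summand and the summand $\rho_c$ of $\rho_a\otimes\rho_b$, and take identities in the remaining cases. The displayed formulas then give exactly Definition \ref{def:standard}; compare \cite{HL}. This covers the Haagerup category ($G=\Z/3\Z$) and the categories for $\Z/5\Z$, $\Z/7\Z$ and $\Z/9\Z$ in \cite{Iz,EG}. Existence for all odd cyclic groups is announced in \cite{odd}. We make no use of that result, but our theorems apply to every unitary solution whose cube root of unity is $1$.
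\end{example}

From now on $\cH$ is a fixed category in standard form.

\subsection{Coxeter groups and tori}

Let $\Gamma$ be a nonempty finite simple graph with vertex set $S$. Its Coxeter group $W$ is generated by involutions $s\in S$, with $sts=tst$ if $s,t$ are adjacent and $st=ts$ otherwise. It acts on the root lattice $Q=\bigoplus_s\Z\alpha_s$ and preserves the Cartan pairing $\langle\,,\rangle$. Write $\ell$ for the length function and $W_J$ for the subgroup generated by $J\subset S$. We use three standard facts \cite{BB,Hum}.

\begin{itemize}
\item[(C1)] If $w$ is minimal in $\langle s\rangle w\langle t\rangle$, then either $sw=wt$ and $w\alpha_t=\alpha_s$, or $\ell(swt)=\ell(w)+2$.
\item[(C2)] If $w$ is minimal in $wW_J$, then $\ell(wx)=\ell(w)+\ell(x)$ for all $x\in W_J$. For $s\in S$, either $sw$ is minimal in a different coset of $W_J$, or $sw=ws'$ for some $s'\in J$ (Deodhar).
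\item[(C3)] Any two reduced words for an element of $W$ are related by braid moves (Matsumoto, Tits).
\end{itemize}

Define
\[
T=G\otimes_\Z Q=\bigoplus_{s\in S}G\alpha_s,\qquad N=T\rtimes W,\qquad N_J=T\rtimes W_J.
\]
We write $e^\tau$ for $\tau\in T$ regarded as an element of $N$. The length of an element of $N$ is the length of its image in $W$.

Since $n$ is odd, $T=G\alpha_s\oplus K_s$ where $K_s=\{\tau:\langle\tau,\alpha_s\rangle=0\}$. Hence $N_s\cong D\times K_s$, and the projection to $D$ sends
\begin{equation}\label{eq:proj}
se^\tau\mapsto\rho_{-\langle\tau,\alpha_s\rangle/2}.
\end{equation}
Thus $\cP_s:=\cH\boxtimes\mathrm{Vec}_{K_s}$ is a unitary fusion category with simple objects indexed by $N_s$. Its symbols are those of $\cH$, and they are invariant under (\ref{eq:gauge}) for all $t_i\in T$. If $w\alpha_t=\alpha_s$, then conjugation by $w$ maps $N_t$ onto $N_s$ and preserves the fusion rules and all symbols.

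\section{The fusion categories $\cH(\Gamma)$}\label{sec:main}

The relation $\rho^2=1+\sum_gg\rho$ has the shape of the quadratic relation in the Yokonuma--Hecke algebra of $SL_2$ \cite{Yo}, with $G$ in place of the multiplicative group of a finite field. This suggests fusion rules for every simply laced type.

\begin{example}
Let $\cH$ be the Fibonacci category. The proposed fusion ring has a basis indexed by $W$ and is generated by elements $X_s$ which satisfy $X_s^2=1+X_s$ and the braid relations. In Type $A_2$ the simple objects have dimensions $1,\phi,\phi,\phi^2,\phi^2,\phi^3$. In Types $A_3$ and $A_4$ there are $24$ and $120$ simple objects, and the global dimensions are $60\phi^6$ and $660\phi^{10}$.
\end{example}

\begin{theorem}\label{th:exist}
There is a semisimple rigid $C^*$-tensor category $\cH(\Gamma)$ whose simple objects $X_x$ are indexed by $x\in N$, with $X_1=\one$, $X_x\otimes X_{e^\tau}\cong X_{xe^\tau}$ and
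\begin{equation}\label{eq:fusion}
X_x\otimes X_s\cong
\begin{cases}
X_{xs}&\text{if }\ell(xs)>\ell(x),\\[2pt]
X_{xs}\oplus\bigoplus_{g\in G}X_{xe^{g\alpha_s}}&\text{if }\ell(xs)<\ell(x).
\end{cases}
\end{equation}
Each $X_s$ generates a fusion subcategory equivalent to $\cH$. In particular, $\cH(\Gamma)$ is a unitary fusion category when $\Gamma$ is a Dynkin diagram of Type A, D or E.
\end{theorem}

The proof occupies the rest of this section. We first construct the linear category underlying $\cH(\Gamma)$, with commuting left and right actions of all the $\cP_s$. We then show that the right actions satisfy the braid relations compatibly with the left actions.

\subsection{Commuting actions}

Let $\cM$ be the category of finite-dimensional $N$-graded Hilbert spaces, with simple objects $[x]$. It carries no tensor product at this point.

In each coset of the form $xN_t$, choose $x$ of minimal length and transport the right regular action of $\cP_t$ along $b\mapsto xb$. Any other choice is $xe^\tau$, so by (\ref{eq:gauge}) the action and its symbols do not depend on the choice. This makes $\cM$ a unitary right $\cP_t$-module category. In the same way, the cosets $N_sx$ make $\cM$ a unitary left $\cP_s$-module category.

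These actions are multiplicity free. The result of applying a sequence of simple objects to $[x]$ therefore has an orthonormal basis of \emph{paths} starting at $x$, graded by their endpoints. We write $\to$ for a right step and $\Rightarrow$ for a left step. The right steps with label $t\in S$ are
\[
x\to xt,\qquad\text{and}\qquad x\to xe^{g\alpha_t}\quad(g\in G)\quad\text{if }\ell(xt)<\ell(x).
\]
Left steps are described symmetrically, and labels in $T$ act by translation. A bimodule constraint compares paths of shape $\Rightarrow\to$ with paths of shape $\to\Rightarrow$. We call it an \emph{exchange}.

\begin{lemma}\label{lem:bimod}
For all $s,t\in S$, these actions extend to a unitary $(\cP_s,\cP_t)$-bimodule structure on $\cM$. An exchange in which one of the two labels lies in $T$ matches paths having the same endpoint, with coefficient $1$. For the labels $s$ and $t$, the exchange of paths from $x$ to $y$ is as follows, where $w\in W$ is the minimal element of $N_sxN_t$.
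\begin{itemize}
\item[(a)] If $sw\neq wt$, it sends $x\Rightarrow px\to pxp'$ to $x\to xp'\Rightarrow pxp'$.
\item[(b)] If $sw=wt$, it is given by the matrix $F^{tbt}_d$ of $\cP_t$, where $b=w^{-1}x$ and $d=w^{-1}y$. A path through the vertex $z$ corresponds to the label $w^{-1}z$.
\end{itemize}
\end{lemma}

\begin{proof}
Both actions preserve the double coset $N_swN_t$, so we treat one double coset at a time, using the two cases of (C1).

Suppose $sw=wt$. Then $N_swN_t=N_sw=wN_t$, and conjugation by $w$ identifies $\cP_t$ with $\cP_s$, symbols included. Transport the regular $\cP_t$-bimodule along $b\mapsto wb$. Its left and right actions are the ones already defined, and its exchanges are as in (b).

Suppose $sw\neq wt$. Then $\ell(awb)=\ell(a)+\ell(w)+\ell(b)$ for $a\in N_s$ and $b\in N_t$. So the left action on $[awb]$ is the regular action on $a$, and the right action is the regular action on $b$. The map $(a,b)\mapsto awb$ is the quotient of $N_s\times N_t$ by the free action
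\[
(a,b)\mapsto(ae^\tau,\,w^{-1}e^{-\tau}w\,b)
\]
of $T$, and a path lifts uniquely once its starting point is lifted. The set $N_s\times N_t$ indexes the simple objects of the bimodule $\cP_s\boxtimes\cP_t$, whose exchanges simply reorder steps in the two coordinates. By (\ref{eq:gauge}), all structure maps of this bimodule are $T$-invariant. They therefore descend, together with their pentagon identities, and this gives (a).

In both cases the assertion about labels in $T$ follows from the construction and Definition \ref{def:standard}(i).
\end{proof}

Let $\cE$ be the category of linear $*$-functors $Y:\cM\to\cM$ equipped, for every $s\in S$, with a unitary structure of left $\cP_s$-module functor. Its morphisms are the natural transformations which are module maps for every $s$. It is a $C^*$-tensor category under $Y\otimes Y':=Y'\circ Y$.

A morphism of $\cE$ which vanishes at $[x]$ vanishes at every summand of $a\cdot[x]$, for all $s$ and all $a\in N_s$. Every vertex can be reached from $1$ by left steps, so
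\begin{equation}\label{eq:ev}
\text{the functor }\cE\to\cM,\quad Y\mapsto Y[1],\quad\text{is faithful.}
\end{equation}
By Lemma \ref{lem:bimod}, the right actions are unitary tensor functors $\cP_t\to\cE$. Denote the images of $t$ and $e^\tau$ by $X_t$ and $X_{e^\tau}$. The latter is right translation, with all exchange coefficients equal to $1$, so it does not depend on $t$.

\subsection{Transport}

Let $Y$ be a tensor product of objects $X_t$. Its module structure
\[
\Lambda_a:Y(a\cdot[x])\to a\cdot Y[x]
\]
moves a left step from the beginning of a path to the end by successive exchanges. For $a\in T$ this is left translation of paths.

\begin{lemma}\label{lem:one}
If $[y]$ has multiplicity one in $Y(s\cdot[x])$, then $\Lambda_s$ sends the unique path ending at $y$ to the unique path ending at $y$, with coefficient $1$.
\end{lemma}

\begin{proof}
Exchanges are isomorphisms, so at each stage exactly one path ends at $y$. Hence no matrix from Definition \ref{def:standard}(ii) is encountered, as these have size at least 2. All other exchange coefficients are $1$.
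\end{proof}

Let $Y'$ be a second such product, with module structure $\Lambda'$. If $w\in W$ and $\ell(sw)>\ell(w)$, the \emph{transport along $s$} of a morphism $f:Y[w]\to Y'[w]$ is
\[
(\Lambda'_s)^{-1}\circ(s\cdot f)\circ\Lambda_s:\ Y[sw]\to Y'[sw].
\]

\begin{lemma}\label{lem:transport}
Let $\beta_w:Y[w]\to Y'[w]$, $w\in W$, be unitaries such that $\beta_{sw}$ is the transport of $\beta_w$ whenever $\ell(sw)>\ell(w)$. Then $Y\cong Y'$ in $\cE$.
\end{lemma}

\begin{proof}
Define $\beta_{e^\tau w}$ by translating $\beta_w$. Fix $s$ and $w$ with $\ell(sw)>\ell(w)$. The part of $\cM$ supported on $N_sw$ is the regular $\cP_s$-module generated by $[w]$. On this part, $\beta_w$ therefore extends to a unique $\cP_s$-module transformation, whose value at $[aw]$ is $(\Lambda'_a)^{-1}(a\cdot\beta_w)\Lambda_a$. This extension commutes with translation by $T$ and agrees with $\beta$ at $w$ and $sw$. So it agrees with $\beta$ on $N_sw=Tw\cup Tsw$. Thus $\beta$ is a module map for every $s$.
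\end{proof}

Now fix $J=\{s_1,s_2\}\subset S$, with roots $\alpha_1,\alpha_2$, and let $\Delta$ be the longest element of $W_J$. Let $Y=X_{s_1}\otimes X_{s_2}\otimes\cdots$ and $Y'=X_{s_2}\otimes X_{s_1}\otimes\cdots$ correspond to its two reduced words. Both functors send $[1]$ to $[\Delta]$, and we let $\beta_1$ be the identity. Every $w\in W_J$ other than $\Delta$ has a unique reduced word, so repeated transport defines $\beta_w$. We must show that the two resulting transports to $\Delta$ agree.

\subsection{Types $A_1\times A_1$ and $A_2$}\label{sec:rank2}

Let $w\in W_J$ have length at most 2. Then $Y[w]$ is isomorphic to the result of applying at most two left steps, with different labels, to $[\Delta]$. These steps multiply by an element of $\{s_1\}\cup e^{G\alpha_1}$ and an element of $\{s_2\}\cup e^{G\alpha_2}$, and the product determines the factors. So $Y[w]$ is multiplicity free. By Lemma \ref{lem:one} and induction, every transport to $w$ matches paths having the same endpoint, with coefficient $1$. When $s_1$ and $s_2$ commute this applies to $w=\Delta$, and there is nothing more to prove.

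\begin{lemma}\label{lem:A2}
If $s_1$ and $s_2$ are adjacent, the two transports to $\Delta=s_1s_2s_1$ agree.
\end{lemma}

\begin{proof}
Record each step of a path in $Y[\Delta]$ by $\mathsf s$ if it multiplies by a reflection and by $\mathsf e$ if it multiplies by an element of $T$. Seven patterns occur. The patterns $\mathsf{sss}$, $\mathsf{sse}$, $\mathsf{ess}$, $\mathsf{ese}$, $\mathsf{ees}$ end over the five distinct elements $1$, $s_1$, $s_2$, $s_2s_1$, $s_1s_2$ of $W_J$, and in each case the endpoint determines the path. At these endpoints both transports have coefficient $1$, by Lemma \ref{lem:one}.

The patterns $\mathsf{eee}$ and $\mathsf{ses}$ end at the elements $y(u,v):=\Delta e^{u\alpha_1+v\alpha_2}$ with $u,v\in G$. Fix $u$ and $v$. The paths ending at $y(u,v)$ in $Y[\Delta]$ and in $Y'[\Delta]$ are, respectively,
\begin{align*}
p_a&:\ \Delta\to y(a,0)\to y(a,v)\to y(u,v),&
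p_*&:\ \Delta\to s_1s_2\to s_1s_2e^{u\alpha_2}\to y(u,u),\\
p'_b&:\ \Delta\to y(0,b)\to y(u,b)\to y(u,v),&
p'_*&:\ \Delta\to s_2s_1\to s_2s_1e^{u\alpha_1}\to y(u,u).
\end{align*}
Here $a,b\in G$, and the starred paths are present only if $u=v$.

Put $x=s_2s_1$ and $z=xe^{u(\alpha_1+\alpha_2)}$. We compute the transport $\beta$ of $\beta_x$ along $s_1$. Among the exchanges below, case (b) of Lemma \ref{lem:bimod} occurs exactly for the right label $s_2$ at a vertex lying over $x$ or $\Delta$. At a vertex over $x$, its matrix is the $1\times1$ matrix $1$.

Prefix each path by $x\Rightarrow\Delta$. The three exchanges for $p_a$ are of kinds (a), (b), (a), the second being at a vertex over $x$. Those for $p_*$ are all of kind (a). They give
\begin{align*}
\Lambda_{s_1}p_a&=\bigl(x\to xe^{a\alpha_1}\to y(a,a)\to y(u,a)\Rightarrow y(u,v)\bigr),\\
\Lambda_{s_1}p_*&=\bigl(x\to s_2\to s_2e^{u\alpha_2}\to z\Rightarrow y(u,u)\bigr).
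\end{align*}
The map $s_1\cdot\beta_x$ replaces the first three steps by the path in $Y'[x]$ with the same endpoint. The results are
\begin{equation}\label{eq:right}
x\to\Delta\to y(u,0)\to m'\Rightarrow y(u,v),\qquad m'=y(u,a)\ \text{ or }\ m'=z.
\end{equation}
On the other side, the first two exchanges of $\Lambda'_{s_1}$ are of kind (b) at $x$ and of kind (a) at $\Delta$. They send $p'_b$ and $p'_*$ to
\begin{equation}\label{eq:left}
x\to\Delta\to y(u,0)\Rightarrow m\to y(u,v),\qquad m=y(u,b)\ \text{ or }\ m=xe^{u\alpha_1}.
\end{equation}
So the matrix of $\beta$ is that of the one remaining exchange, which expands (\ref{eq:right}) in terms of (\ref{eq:left}). It is of kind (b), in the coset $xN_{s_2}$. By (\ref{eq:proj}), the label $x^{-1}y(u,c)=s_2e^{u\alpha_1+c\alpha_2}$ projects to $\rho_{u/2-c}$. The outer labels are therefore $\rho_0,\rho_{u/2},\rho_0,\rho_{u/2-v}$, and Definition \ref{def:standard}(ii) says that
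\begin{equation}\label{eq:first}
\text{the coefficient of $p'_b$ in $\beta p_a$ is }A(u-a-b,\,u-v).
\end{equation}
The entries involving one starred path are $\delta^{-1/2}$, and the entry involving both is $\delta^{-1}$.

Let $\tilde\beta$ be the transport of $\beta_{s_1s_2}$ along $s_2$. The same computation with the indices $1$ and $2$ interchanged gives its inverse:
\begin{equation}\label{eq:second}
\text{the coefficient of $p_a$ in $\tilde\beta^{-1}p'_b$ is }A(v-a-b,\,v-u),
\end{equation}
and the starred entries are as before. Equation (\ref{eq:sym}) with $h=u-a-b$ and $k=u-v$ says that (\ref{eq:second}) is the complex conjugate of (\ref{eq:first}). Thus $\tilde\beta^{-1}=\beta^*$. Since $\beta$ is unitary, $\tilde\beta=\beta$.
\end{proof}

\subsection{Arbitrary type}

\begin{lemma}\label{lem:braid}
The objects $X_s\in\cE$ satisfy the braid relations of $W$ up to isomorphism.
\end{lemma}

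\begin{proof}
Keep $J$, $Y$ and $Y'$ as above. Section \ref{sec:rank2} provides unitaries $\beta_x$, $x\in W_J$, which are compatible with transport along the elements of $J$. Let $w$ be minimal in $wW_J$. By (C2), left translation $N_J\to wN_J$ preserves the right steps with labels in $J$. Define $\beta_{wx}$ to be the translate of $\beta_x$. We verify the hypothesis of Lemma \ref{lem:transport}. Let $s\in S$ satisfy $\ell(swx)>\ell(wx)$.

Suppose first that $sw$ is minimal in a different coset. Then $sy\neq yt$ for all $y\in wW_J$ and $t\in J$, so all the relevant exchanges are of kind (a), with $p=s$. Transport along $s$ is then left translation by $s$, which sends $\beta_{wx}$ to $\beta_{swx}$ by definition.

Otherwise $sw=ws'$ with $s'\in J$, and $w\alpha_{s'}=\alpha_s$ by (C1). Translation by $w$ carries the left steps with label $s'$ in $N_J$ to those with label $s$ in $wN_J$. It also carries minimal elements of double cosets to minimal elements, and so preserves both rules of Lemma \ref{lem:bimod}. The required identity is thus the translate of the statement that $\beta_{s'x}$ is the transport of $\beta_x$.
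\end{proof}

\begin{proof}[Proof of Theorem \ref{th:exist}]
For $x=e^\tau s_1\cdots s_m$, where the word is reduced, put
\[
X_x=X_{e^\tau}\otimes X_{s_1}\otimes\cdots\otimes X_{s_m}\in\cE.
\]
By Lemma \ref{lem:braid} and (C3), its isomorphism class depends only on $x$. Since $X_x[1]=[x]$, statement (\ref{eq:ev}) shows that $\mathrm{Hom}(X_x,X_y)$ is $\mathbb C$ for $x=y$ and zero otherwise.

The tensor functors $\cP_s\to\cE$ give $X_{e^\tau}\otimes X_{e^{\tau'}}\cong X_{e^{\tau+\tau'}}$, as well as
\[
X_s\otimes X_{e^\tau}\cong X_{e^{s\tau}}\otimes X_s,\qquad X_s\otimes X_s\cong\one\oplus\bigoplus_{g\in G}X_s\otimes X_{e^{g\alpha_s}}.
\]
The rule for $X_x\otimes X_{e^\tau}$ follows. The first case of (\ref{eq:fusion}) holds by definition, and the second follows on writing $X_x\cong X_{xs}\otimes X_s$.

Hence the finite direct sums of the $X_x$ form a full semisimple $C^*$-tensor subcategory $\cH(\Gamma)\subset\cE$. It is rigid because its generators are images of dualizable objects under tensor functors. Finally, $\cP_s\to\cH(\Gamma)$ sends distinct simple objects to distinct simple objects, so it is fully faithful.
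\end{proof}

For the rest of the paper, $\Gamma$ is a connected Dynkin diagram of Type A, D or E, of rank $r\geq2$ and with $\nu$ positive roots. Put $q=\delta^2$ and
\[
P(q)=\sum_{w\in W}q^{\ell(w)}=\prod_{i=1}^r\frac{q^{d_i}-1}{q-1}.
\]
Since $\dim X_x=\delta^{\ell(x)}$, we have $\dim\cH(\Gamma)=n^rP(q)$. This is (\ref{eq:order}), because $q-1=n\delta$.

\begin{corollary}
There is an irreducible hyperfinite subfactor of finite depth and index $q^r$ whose even part is $\cH(\Gamma)$.
\end{corollary}

\begin{proof}
Number the vertices $s_1,\ldots,s_r$ and put $w_j=s_1\cdots s_j$. The object $X=X_{w_r}$ is simple, with $\dim(X)^2=q^r$. For every $j$, the object $X\otimes X^*$ contains $X_{w_{j-1}}\otimes X_{s_j}\otimes X_{w_{j-1}}^*$. By induction on $j$ it generates every $X_{s_j}$, and hence all of $\cH(\Gamma)$. Now apply Popa's reconstruction theorem \cite{Po} to the standard invariant generated by $X$.
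\end{proof}

\section{Simple modular tensor categories}\label{sec:simple}

\subsection{The algebra of Type D}

A simply connected Chevalley group has a center, and so does $N$. Let
\[
H=\{\tau\in T:\langle\tau,\alpha_s\rangle=0\text{ for all }s\in S\}.
\]
This is the kernel of the Cartan matrix on $G^r$. It vanishes when $n$ is prime to the determinant of that matrix, and in particular in the Fibonacci case.

For $\tau\in H$, left and right translation by $e^\tau$ coincide. For $Y\in\cH(\Gamma)$, the structure map $\Lambda_{e^\tau}$ is therefore an isomorphism of functors $X_{e^\tau}\otimes Y\to Y\otimes X_{e^\tau}$. It is natural and multiplicative in $Y$, and multiplicative in $\tau$. It is a morphism of $\cE$, since by (\ref{eq:gauge}) all exchanges are invariant under translation by the central element $e^\tau$. For invertible $Y$ it is the identity.

So the objects $X_{e^\tau}$, $\tau\in H$, lift to a pointed Tannakian subcategory of $\cZ(\cH(\Gamma))$. Let $R$ be its regular algebra. Using (F3), define
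\[
\Hbar(\Gamma)=\cH(\Gamma)_R,\qquad\cS(\cH,\Gamma)=\cZ(\cH(\Gamma))_R^0\simeq\cZ(\Hbar(\Gamma)).
\]
Since $H$ acts freely on $N$, the simple objects of $\Hbar(\Gamma)$ are free modules. They are indexed by $N/H$ and obey the rules (\ref{eq:fusion}), and we continue to denote them by $X_x$.

\subsection{Fusion subcategories}

\begin{theorem}\label{th:sub}
The fusion subcategories of $\cH(\Gamma)$ correspond bijectively to pairs $(J,U)$, where $J\subset S$ and $U\subset T$ is a subgroup containing $G\alpha_s$ for all $s\in J$. The simple objects of the subcategory are indexed by $U\rtimes W_J$. The fusion subcategories of $\Hbar(\Gamma)$ correspond in the same way to the pairs with $H\subset U$.
\end{theorem}

\begin{proof}
Such a subgroup $U$ is $W_J$-stable, because $s\tau-\tau\in G\alpha_s$. By (\ref{eq:fusion}), each pair defines a fusion subcategory.

Conversely, given a fusion subcategory $\cK$ of either category, put $J=\{s:X_s\in\cK\}$ and $U=\{\tau:X_{e^\tau}\in\cK\}$. If $s\in J$, then $G\alpha_s\subset U$ by (\ref{eq:fusion}). Suppose $X_x\in\cK$ and $\ell(xs)<\ell(x)$. Then
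\[
X_x^*\otimes X_x\cong X_s\otimes X_{xs}^*\otimes X_{xs}\otimes X_s\supset X_s\otimes X_s\supset X_s.
\]
So $s\in J$, and $X_{xs}\subset X_x\otimes X_s$ lies in $\cK$. Induction on length gives $x\in U\rtimes W_J$.
\end{proof}

\begin{theorem}\label{th:simple}
The unitary modular tensor category $\cS(\cH,\Gamma)$ is simple, of dimension $(n^rP(q)/|H|)^2$. For every irreducible representation $E$ of $W$, it has a simple object whose dimension is the generic degree $D_E(q)$.
\end{theorem}

\begin{proof}
Write $\cA=\Hbar(\Gamma)$, so that $\dim\cA=n^rP(q)/|H|$. Let $\cD\neq\mathrm{Vec}$ be a fusion subcategory of $\cZ(\cA)$, and let $Z$ be the sum of its simple objects. The simple summands of $Z$ in $\cA$ span a fusion subcategory, with pair $(J,U)$ say. We claim that $J=S$.

Suppose $\emptyset\neq J\neq S$, and choose adjacent vertices $s\in J$ and $t\notin J$. Then $X_{st}$ is a summand of $Z\otimes X_t\cong X_t\otimes Z$. But all summands of the latter lie over $tW_J$, and $st\notin tW_J$. This is a contradiction.

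Suppose $J=\emptyset$, and let $Z=\bigoplus_{\tau\in T/H}Z_\tau$ be the isotypic decomposition in $\cA$. The half-braiding maps $Z_\tau\otimes X_s$ onto $X_s\otimes Z_{s\tau}$. Applying it twice, it maps $Z_\tau\otimes X_s^{\otimes2}$ onto $X_s^{\otimes2}\otimes Z_\tau$. Naturality with respect to the embedding $X_s\to X_s^{\otimes2}$ now forces $s\tau=\tau$ in $T/H$ whenever $Z_\tau\neq0$. This means that $\langle\tau,\alpha_s\rangle\alpha_s\in H$, and pairing with an adjacent root gives $\langle\tau,\alpha_s\rangle=0$. As $s$ was arbitrary, $\tau\in H$.

Thus $Z=V\otimes\one$ for a vector space $V$. Its half-braiding assigns an element of $GL(V)$ to each simple object of $\cA$, and each summand of a tensor product receives the product of the elements assigned to the factors. Since $X_{se^{g\alpha_s}}\subset X_s\otimes X_s$ for all $g$, including $g=0$, these objects all receive the identity. They generate $\cA$, so $Z$ is a trivial object of $\cZ(\cA)$. This contradicts $\cD\neq\mathrm{Vec}$ and proves the claim.

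It follows that $U=T$ and that $\cD\to\cA$ is surjective. By (F1), $\dim\cD\geq\dim\cA$. If $\cD$ were proper, the same would apply to $\cD'$. Then (F2) would give $\dim\cD=\dim\cA$, so $\cA\simeq\cD$ would be braided. This is impossible, since $X_s\otimes X_t\not\cong X_t\otimes X_s$ for adjacent $s,t$. Hence $\cZ(\cA)$ is simple.

For the last assertion, let $\epsilon$ be the average of the invertible objects in the complexified Grothendieck ring of $\cA$. It is a central idempotent. The elements $h_w=\delta^{\ell(w)}\epsilon X_w$, $w\in W$, form a basis of the corresponding block. They multiply as the standard basis of the Iwahori--Hecke algebra, with $h_s^2=q\epsilon+(q-1)h_s$. On this block the coefficient of $\one$ is $|T/H|^{-1}$ times the standard trace. By the definition of the generic degrees \cite[Section 8.1]{GP}, the standard trace is $\sum_E\chi_ED_E(q)/P(q)$. So $f_E=\dim(\cA)/D_E(q)$, and (F4) applies.
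\end{proof}

\begin{corollary}
There are simple unitary modular tensor categories of every simply laced type of rank at least 2 in which all objects have dimensions in $\Z[\phi]$. In Type $A_r$ the global dimension is
\[
\prod_{j=2}^{r+1}\bigl(1+\phi^2+\cdots+\phi^{2j-2}\bigr)^2.
\]
\end{corollary}

\begin{proof}
Take $\cH$ to be the Fibonacci category. The forgetful functor from the center preserves dimensions.
\end{proof}

\subsection{Comparison with known families}

\begin{theorem}\label{th:new}
\begin{itemize}
\item[(a)] If $n+r$ is sufficiently large, then $\cS(\cH,\Gamma)$ does not have the fusion rules of a fusion subcategory of $\cC(\mathfrak g,k)_{R'}^0$, for any simple Lie algebra $\mathfrak g$, level $k$ and algebra $R'$ of Type D.
\item[(b)] If $r\geq4$, then neither $\cH(\Gamma)$ nor $\Hbar(\Gamma)$ is Morita equivalent to a quadratic fusion category.
\end{itemize}
\end{theorem}

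\begin{proof}
(a) Let $\mathbb K_0=\mathbb Q(\dim\cC(\mathfrak g,k))$. Gannon and Schopieray \cite{GS} prove the following for every simple object $\lambda\in\cC(\mathfrak g,k)$: we have $\dim(\lambda)^2\in\mathbb K_0$, and the field $\mathbb Q(\dim\lambda)$ either is $\mathbb Q$ or contains $\mathbb K_0$. They also list the finitely many pairs $(\mathfrak g,k)$ for which $\mathbb K_0$ is quadratic.

The sign representation of $W$ has generic degree $q^\nu$, so $\cS(\cH,\Gamma)$ has a simple object of this dimension. A simple $R'$-module is a sum of translates of a single $\lambda$ by invertible objects, so its dimension is a rational multiple of $\dim\lambda$. Both $q^\nu$ and its square are quadratic irrationals. A coincidence of fusion rules would therefore force $\mathbb K_0$ to be quadratic, and this would bound $\dim\cS(\cH,\Gamma)$. But $\dim\cS(\cH,\Gamma)\geq q^{2\nu}$, which tends to infinity with $n+r$.

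(b) Let $\Omega$ be the dimension of either category, and denote conjugation in $\mathbb Q(\delta)$ by a prime. Since $q'=q^{-1}$, we have $\Omega/\Omega'=q^\nu$. Dimension is a Morita invariant, so suppose that some quadratic category has dimension $\Omega$. Say it has $m$ invertible objects, and that a noninvertible simple object $X$ has dimension $d$ and a stabilizer of order $a$. Decomposing $X\otimes X^*$ gives $d^2=a+bd$ with $b\in\Z$, and $\Omega=m(1+d^2/a)$. As $\Omega$ is irrational, $d'=-a/d$. Hence $\Omega/\Omega'=d^2/a$ and $\Omega=m(1+q^\nu)$. By (\ref{eq:order}),
\begin{equation}\label{eq:div}
1+q^\nu\quad\text{divides}\quad\textstyle\prod_i(q^{d_i}-1).
\end{equation}

Consider the integers $u_j=(\delta^j-\delta'^j)/(\delta-\delta')$. By Carmichael's theorem \cite{Ca}, for $j>12$ some prime $p$ divides $u_j$ and no earlier term. Take $j=2\nu$ if $\nu$ is even and $j=\nu$ if $\nu$ is odd. For $r\geq4$ this is a composite number greater than 12. Let $\mathfrak p$ be a prime of $\mathbb Q(\delta)$ over $p$. If $\mathfrak p$ divided $\delta-\delta'$, then $u_i\equiv i\delta^{i-1}$ modulo $\mathfrak p$, which would give $j=p$. So $\delta/\delta'=-q$ has order $j$ modulo $\mathfrak p$. As $j>3$ and the residue field has at most $p^2$ elements, $p$ is odd. It follows that $q$ has order $2\nu$ modulo $\mathfrak p$. Thus $\mathfrak p$ divides $1+q^\nu$. It divides no $q^{d_i}-1$, because $d_i\leq2\nu/r$. This contradicts (\ref{eq:div}).
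\end{proof}

\section{Observations, problems and questions}\label{sec:quest}

The categories $\cS(\cH,\Gamma)$ are simple but far from completely anisotropic. The fusion subcategories of a fusion category correspond to the \'etale subalgebras of the canonical Lagrangian algebra in its center \cite[Theorem 4.10]{DMNO}. By Theorem \ref{th:sub}, $\cS(\cH,\Gamma)$ therefore contains a chain of $r$ nontrivial connected \'etale algebras, although it has no Tannakian subcategory other than $\mathrm{Vec}$. Its Witt class is trivial, so the conjecture that quantum groups generate the unitary Witt group \cite{DMNO,Sch,Atlas} is unaffected.

Theorem \ref{th:new}(a) concerns algebras of Type D. For a fixed $\mathfrak g$ it extends to all connected \'etale algebras, since exceptional ones occur at only finitely many levels \cite{Ga}. We have not proved this extension uniformly in $\mathfrak g$.

\begin{problem}
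Compute the modular data of $\cS(\cH,\Gamma)$.
\end{problem}

Theorem \ref{th:simple} locates the analogues of the unipotent principal series characters. One expects the remaining simple objects to be organized by twisted tori, as in Deligne--Lusztig theory, and to reduce in rank one to the modular data studied in \cite{EG}.

Outside Section \ref{sec:rank2}, the construction of $\cH(\Gamma)$ uses little more than gauge invariance and Deodhar's lemma. Other inputs should therefore require only a new calculation in rank two.

\begin{question}
Is there a version of Theorem \ref{th:exist} for the near-group categories of \cite{RW}, or for groups $G$ of even order? Is there a version for diagrams which are not simply laced, possibly with different categories at the long and short roots?
\end{question}

Liu's classification \cite{Liu} indicates that two Fibonacci objects cannot satisfy a longer braid relation, so the last question calls for other inputs.

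{\footnotesize
\begin{thebibliography}{99}
\bibitem{AH} M.~Asaeda and U.~Haagerup. Exotic subfactors of finite depth with Jones indices $(5+\sqrt{13})/2$ and $(5+\sqrt{17})/2$. \emph{Comm. Math. Phys.} 202, 1999.
\bibitem{Atlas} J.~Berean-Dutcher, C.~Cordova, J.~Parra-Martinez and R.~Tuddenham. The Anyon Atlas. arXiv:2610.25439.
\bibitem{BMPS} S.~Bigelow, S.~Morrison, E.~Peters and N.~Snyder. Constructing the extended Haagerup planar algebra. \emph{Acta Math.} 209, 2012.
\bibitem{BB} A.~Bj\"orner and F.~Brenti. \emph{Combinatorics of Coxeter groups}. Springer, 2005.
\bibitem{Ca} R.~D. Carmichael. On the numerical factors of the arithmetic forms $\alpha^n\pm\beta^n$. \emph{Ann. of Math.} 15, 1913.
\bibitem{CGGS} R.~Casals, E.~Gorsky, M.~Gorsky and J.~Simental. Algebraic weaves and braid varieties. arXiv:2012.06931.
\bibitem{odd} \emph{Cyclic Haagerup--Izumi fusion categories at every odd order}. Preprint, 2026. Cited in A.~Schopieray, Y.~Wang and Z.~Yu, Stretched near-groups, arXiv:2611.11240.
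\bibitem{DMNO} A.~Davydov, M.~M\"uger, D.~Nikshych and V.~Ostrik. The Witt group of non-degenerate braided fusion categories. \emph{J. Reine Angew. Math.} 677, 2013.
\bibitem{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych and V.~Ostrik. \emph{Tensor categories}. American Mathematical Society, 2015.
\bibitem{ENO} P.~Etingof, D.~Nikshych and V.~Ostrik. Weakly group-theoretical and solvable fusion categories. \emph{Adv. Math.} 226, 2011.
\bibitem{EG} D.~E. Evans and T.~Gannon. The exoticness and realisability of twisted Haagerup--Izumi modular data. \emph{Comm. Math. Phys.} 307, 2011.
\bibitem{FG} V.~Fock and A.~Goncharov. Moduli spaces of local systems and higher Teichm\"uller theory. \emph{Publ. Math. IH\'ES} 103, 2006.
\bibitem{GK} D.~Gang and D.~Kim. Generalized non-unitary Haagerup--Izumi modular data from 3D S-fold SCFTs. \emph{J. High Energy Phys.}, 2023.
\bibitem{Ga} T.~Gannon. Exotic quantum subgroups and extensions of affine Lie algebra VOAs, part I. arXiv:2301.07287.
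\bibitem{GS} T.~Gannon and A.~Schopieray. Algebraic number fields generated by Frobenius--Perron dimensions in fusion rings. arXiv:1912.12260.
\bibitem{GTZ} S.~Garoufalidis, D.~Thurston and C.~Zickert. The complex volume of $SL(n,\mathbb C)$-representations of 3-manifolds. \emph{Duke Math. J.} 164, 2015.
\bibitem{GP} M.~Geck and G.~Pfeiffer. \emph{Characters of finite Coxeter groups and Iwahori--Hecke algebras}. Oxford University Press, 2000.
\bibitem{HL} T.-C. Huang and Y.-H. Lin. The $F$-symbols for transparent Haagerup--Izumi categories with $G=\Z_{2n+1}$. arXiv:2007.00670.
\bibitem{Hum} J.~E. Humphreys. \emph{Reflection groups and Coxeter groups}. Cambridge University Press, 1990.
\bibitem{Iz} M.~Izumi. The structure of sectors associated with Longo--Rehren inclusions II. Examples. \emph{Rev. Math. Phys.} 13, 2001.
\bibitem{IMP} M.~Izumi, S.~Morrison and D.~Penneys. Quotients of $A_2*T_2$. \emph{Canad. J. Math.} 68, 2016.
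\bibitem{Liu} Z.~Liu. Composed inclusions of $A_3$ and $A_4$ subfactors. \emph{Adv. Math.} 279, 2015.
\bibitem{Mu} M.~M\"uger. On the structure of modular categories. \emph{Proc. London Math. Soc.} 87, 2003.
\bibitem{Os} V.~Ostrik. Pivotal fusion categories of rank 3. \emph{Mosc. Math. J.} 15, 2015.
\bibitem{Po} S.~Popa. Classification of amenable subfactors of type II. \emph{Acta Math.} 172, 1994.
\bibitem{RW} D.~Radchenko and C.~Wheeler. Real quadratic fields and finite quantum dilogarithms I. Preprint, 2026.
\bibitem{Sch} A.~Schopieray. Prime decomposition of modular tensor categories of local modules of Type D. arXiv preprint, 2018.
\bibitem{Yo} T.~Yokonuma. Sur la structure des anneaux de Hecke d'un groupe de Chevalley fini. \emph{C. R. Acad. Sci. Paris} 264, 1967.
\end{thebibliography}}

\end{document}
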